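\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[shortlabels]{enumitem}

\newtheorem{mainth}{Theorem}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{question}{Question}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\tr}{tr}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Almost Einstein metrics on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a smooth closed manifold with $\dim(M)\ge 14$. We show that for every $\eps>0$ there is a Riemannian metric on $M$ whose Ricci curvature lies between $-1-\eps$ and $-1+\eps$. The same holds in dimensions $10$ and $12$, and for orientable manifolds of dimension $8$.
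\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In dimension $n\ge3$, neither negative scalar curvature \cite{Aub} nor negative Ricci curvature \cite{Lo} restricts the topology of a closed manifold. Lohkamp's metrics even satisfy $-a(n)<\Ric<-b(n)<0$, with constants depending only on $n$. Whether every closed manifold of dimension $n\geq5$ carries an Einstein metric is an old open problem \cite{Bes}. We show that in each fixed high dimension the pinching in Lohkamp's theorem can be made \emph{arbitrarily close to the Einstein condition}, on every closed manifold.

Call a metric $g$ \emph{$\eps$-Einstein} if the eigenvalues of $\Ric(g)$ lie in $(-1-\eps,-1+\eps)$.

\begin{mainth}\label{thm:main}
Let $M^n$ be a closed manifold. Suppose that $n\ge14$, or $n\in\{10,12\}$, or that $n=8$ and $M$ is orientable. Then $M$ admits an $\eps$-Einstein metric for every $\eps>0$.
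\end{mainth}

Thus, in these dimensions, no obstruction to Einstein metrics can be stable under $C^0$-small perturbations of the Ricci tensor. The theorem applies for instance to tori and to all exotic spheres.

B\"ohm, Buttsworth and Clarke \cite{BBC} studied the space $\mathcal N_\mu$ of metrics with a given volume density. They proved that for $n\ge5$ the scalar curvature tends uniformly to $-\infty$ along generic Ebin geodesics. Our metrics can be given arbitrarily large volume. So by scaling and Moser's theorem \cite{Msr}, for $M$ as in Theorem \ref{thm:main} there are $g_i\in\mathcal N_\mu$ with
\[
R(g_i)\to-\infty\qquad\text{and}\qquad \big|\Ric(g_i)-\tfrac1nR(g_i)g_i\big|\big/|R(g_i)|\to0
\]
uniformly on $M$.

Theorem \ref{thm:main} fails for $S^3$ by the Cartan--Hadamard theorem, and for $T^4$ by the Gauss--Bonnet formula. We do not know whether it holds for all $n\ge5$. Our metrics degenerate as $\eps\to0$, and we do not obtain exact solutions.

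\begin{question}
Can the metrics of Theorem \ref{thm:main} be chosen so that they can be perturbed to Einstein metrics?
\end{question}

Let us describe the proof. All hyperbolic metrics are normalised by $\Ric=-g$. An end of the form $dr^2+e^{2r/\sqrt{n-1}}\gamma$ is very flexible: one can deform $\gamma$ at will and attach handles of index at most $n-2$, with arbitrarily small error. The difficulty is to close up such an expanding end. We do this by converting it into the end of a Riemannian product.

\begin{mainth}\label{thm:surface}
Let $(S^m,\gamma)$ be a closed, connected, parallelizable Riemannian manifold with $m\ge5$, and let $\eps>0$. There are closed orientable hyperbolic surfaces $\Sigma$ with the following property. If $V$ is compact and connected, $\partial V=S\times\Sigma$, and $\pi_1(\partial V)\to\pi_1(V)$ is onto, then the interior of $V$ has an $\eps$-Einstein metric which on the end equals
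\[
\big(dr^2+e^{2r/\sqrt m}\gamma\big)+g_\Sigma .
\]
\end{mainth}

The conversion takes place in the space of metrics on $S$ with fixed volume form. Diagonal metrics form a flat in this space, whose straight lines are Ebin geodesics. Every immersion into the flat with small second fundamental form defines an almost Einstein metric. We show that the dimension of the immersed manifold can be changed, by means of special solutions of an ordinary differential equation.

Theorem \ref{thm:surface} lets us insert an arbitrary orientable manifold into $F\times\Sigma$, provided that $F$ is an almost Einstein homology sphere of dimension at least six which contains a large hyperbolic ball. The third result supplies such an $F$.

\begin{mainth}\label{thm:six}
For every $\eps>0$ there is an $\eps$-Einstein integral homology $6$-sphere which contains a hyperbolic ball of radius $1/\eps$.
\end{mainth}

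This manifold is obtained from a cyclic quotient of a product of two homology $3$-spheres. Its fundamental group is removed at the end, by gluing Schwarzschild metrics into $F\times\Sigma$.

Several ingredients have predecessors. Our linear models are Einstein solvmanifolds of the kind studied by Heber \cite{Heb}. The ansatz of Section \ref{sec:walls} resembles the Q-lattices of Donos and Gauntlett \cite{DG}. The handles use multiply warped Einstein metrics as in B\"ohm \cite{Bo}, in the spirit of Gromov--Lawson surgery \cite{GL}. Toral fillings were used by Anderson \cite{An} and Bamler \cite{Ba}, and slowly deformed cusps appear in \cite{HJ}. Periodic Schwarzschild metrics go back to \cite{My1,KN}, and homology $3$-spheres with large hyperbolic balls to \cite{BD}. For recent constructions of Einstein and nearly Einstein metrics in dimension four, see \cite{Oz,Kerr,Diam}.

\section{Slowly varying Einstein metrics}

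\subsection{Conventions}
The \emph{error} of $g$ is the supremum of the operator norm of $\Ric(g)+g$. It is \emph{small} if it can be made less than any given $\eps$ by choosing the parameters of the construction in the stated order. Two elementary devices will be used throughout.

\emph{Gluing.} Metrics which are sufficiently $C^2$-close on an overlap can be interpolated by a cutoff function, with a small change in the error.

\emph{Slow variation.} Let $g_t$ be a smooth compact family of metrics with error less than $\eps$. Replace $t$ by a function $t(x/L)$ of some of the coordinates. As $L\to\infty$, the resulting metric is $C^2$-close near each point to a member of the family, so it is $\eps$-Einstein for large $L$. This applies on compact sets, and to families which are homogeneous in their non-compact directions.

\subsection{Metrics associated with immersions}
Let $(B,h)$ be a Riemannian manifold and $u:B\to\RR^m$. Put $|u|_1=\sum_\alpha u_\alpha$ and $g=h+\sum_\alpha e^{2u_\alpha}dy_\alpha^2$. Then
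\begin{equation}\label{eq:ric}
\Ric(g)=\Ric(h)-\nabla^2|u|_1-\sum_\alpha du_\alpha^2-\sum_\alpha\big(\Delta u_\alpha+\langle\nabla |u|_1,\nabla u_\alpha\rangle\big)e^{2u_\alpha}dy_\alpha^2 .
\end{equation}
Let $\one=(1,\dots,1)$ and $\RR^m_0=\one^\perp$. Given a metric $\sigma$ on $B$ and a map $c:B\to\RR^m_0$, consider
\begin{equation}\label{eq:gc}
g_{\sigma,c}=dr^2+\sigma+\sum_\alpha e^{2(v+c_\alpha)}dy_\alpha^2,\qquad v=r/\sqrt m .
\end{equation}
We call $v$ the \emph{height}. By \eqref{eq:ric}, the components of $\Ric+g$ are
\begin{equation}\label{eq:err}
\Ric(\sigma)+\sigma-|dc|^2\qquad\text{and}\qquad-\Delta_\sigma c,
\end{equation}
where $|dc|^2=\sum dc_\alpha^2$. If $c$ is an immersion and $\sigma=|dc|^2$, we write $g_c$. Its error is $O(\theta)$ if the second fundamental form of $c$ has norm at most $\theta\le1$.

For a linear isometric embedding $c:\RR^d\to\RR^m_0$, the metric $g_c$ is Einstein. We call it a \emph{linear model of type $(d,m)$}. Type $(0,m)$ is $\HH^{m+1}$. A product of $d+1$ hyperbolic spaces, in horospherical coordinates, is a linear model of type $(d,m)$.

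\begin{lem}\label{lem:homotopy}
Let $c_0,c_1:B\to\RR^m_0$ be regularly homotopic immersions with second fundamental forms at most $\theta$. Suppose that $B$ is closed, or that $B=\RR$ and outside a compact set the homotopy is a fixed straight line. Then $g_{c_0}$ can be changed above any given height so as to equal $g_{c_1}$ at large heights, with error $O(\theta)$. The change takes place over a compact subset of $B$.
\end{lem}

\begin{proof}
Dilate $c_0$ by a large factor, follow the dilated homotopy, and contract to $c_1$. If $B=\RR$, dilate about a point of the line and reparametrise so that the ends stay fixed. The second fundamental form is at most $\theta$ along this path. Traverse the path slowly in $r$.
\end{proof}

\subsection{Funnels}
In dimension $n$ put $\lambda=(n-1)^{-1/2}$. A \emph{funnel over $(S,\gamma)$} is an end $[r_0,\infty)\times S$ with the metric $dr^2+e^{2\lambda r}\gamma$. Its error at $r$ is $O(e^{-2\lambda r})$. We allow non-compact $S$ if $\gamma$ has bounded curvature.

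\begin{lem}\label{lem:funnel}
Let $g$ be $\eps$-Einstein. Suppose that $z^2g$ extends smoothly to a boundary $S=\{z=0\}$, on which $|dz|=\lambda$, and that $g$ is a funnel over the complement of a compact subset of $S$. Let $\gamma$ be a metric on $S$ which agrees with the given one outside a compact set. Then $g$ can be changed arbitrarily far out, over a compact subset of $S$, to an $\eps$-Einstein metric with a funnel over $(S,\gamma)$.
\end{lem}

\begin{proof}
In a suitable collar, $g=dr^2+e^{2\lambda r}(\gamma_0+O(e^{-\lambda r}))$ with $z=e^{-\lambda r}$. Cut off the remainder far out, and then vary $(1-t)\gamma_0+t\gamma$ slowly in $r$.
\end{proof}

Consider positive functions $f,b_1,\dots,b_j$ of $t$ with multiplicities $k-1,n_1,\dots,n_j$ adding up to $n-1$. Put $H=(k-1)f'/f+\sum n_ib_i'/b_i$ and $\mathcal D=\partial_t^2+H\partial_t$. The equations
\begin{equation}\label{eq:warp}
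\mathcal D\log f=1+(k-2)f^{-2},\qquad \mathcal D\log b_i=1-\tau_ib_i^{-2}
\end{equation}
are the tangential Einstein equations for $dt^2+f^2g_{S^{k-1}}+\sum b_i^2g_i$, where $\Ric(g_i)=-\tau_ig_i$. For $k\ge2$ and the data $f(0)=0$, $f'(0)=1$, $b_i'(0)=0$, there is a smooth local solution. It is Einstein and depends smoothly on $\tau_i$ and $b_i(0)$; see \cite{Bo,EW}.

\begin{lem}\label{lem:warp}
Take these initial data, or omit $f$ and assume $b_i'(0)\ge0$. If $0\le\tau_i<b_i(0)^2$ for all $i$, then the solution exists for all $t\geq0$. All its logarithmic derivatives converge exponentially to $\lambda$, uniformly in compact families.
\end{lem}

\begin{proof}
Each logarithmic derivative $y$ satisfies $y'=s-Hy$, where $s$ is the right-hand side in \eqref{eq:warp}. Hence all the functions increase, and away from $t=0$ each $s$ lies between two positive constants. Now $H'+H^2$ is the sum of the $s$ with multiplicities. So $H$, and then each $y$, stays between positive constants. The functions therefore grow exponentially and $s\to1$ exponentially. It follows that $H\to\sqrt{n-1}$ and $y\to\lambda$ exponentially.
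\end{proof}

\section{Attaching handles}

\begin{defin}
A compact connected manifold $V$, possibly closed, is \emph{admissible} if for every $\eps>0$ its interior has an $\eps$-Einstein metric which has a funnel over $\partial V$ and contains a hyperbolic ball of radius $1/\eps$.
\end{defin}

\begin{lem}\label{lem:handle}
Let $X^n$ be $\eps$-Einstein with a funnel over $S$. Let $P^{n-k}$ be a compact manifold with a flat Euclidean $D^k$-bundle, and attach this bundle to $S$ along its restriction to $Q=\partial P$. Suppose that $k\ge2$, or that $k=1$ and $P$ is a closed admissible manifold with a ball removed.

Then the new manifold has an $\eps$-Einstein metric with a funnel. The old metric is changed only far out and near $Q$. If $k\geq2$ and all the data have a torus factor under which the metric is invariant, then the new metric is invariant too.
\end{lem}

\begin{proof}
By Lemma \ref{lem:funnel}, we may assume that near $Q$ the funnel is
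\[
(\lambda z)^{-2}(dz^2+|d\xi|^2+\gamma_Q),\qquad \xi\in D^k .
\]
Substitute $z=e^{-\lambda s}/\cosh\lambda t$ and $|\xi|=e^{-\lambda s}\tanh\lambda t$. The metric becomes
\[
dt^2+\lambda^{-2}\sinh^2(\lambda t)\,g_{S^{k-1}}+\cosh^2(\lambda t)\,g_P,\qquad g_P=ds^2+a(s)^2\gamma_Q,
\]
with $a=e^{\lambda s}/\lambda$. We replace the region $s\ge s_0$, for large $s_0$.

Let $k\ge2$. Let $a'/a$ decrease slowly from $\lambda$ to $0$. Then close up $g_P$ with a fixed metric on $P$, cylindrical near $Q$ and scaled by the final value of $a$. The tensor $\Ric(g_P)+\tau g_P$ is small, where $\tau=(n-k-1)(a'/a)^2<1$ varies slowly.

Let $(f_\tau,b_\tau)$ solve \eqref{eq:warp} with $b_\tau(0)=1$. By Lemma \ref{lem:warp} we can cut these functions off at a large value of $t$, beyond which they are multiples of $\sinh\lambda t$ and $\cosh\lambda t$. At the initial value of $\tau$ nothing needs to be changed. The $\tau$-derivatives of $\log f_\tau$ and $\log b_\tau$ are then bounded, together with their $t$-derivatives, and $b_\tau\geq1$. So slow variation applies uniformly in $t$ to
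\[
dt^2+f_\tau^2g_{S^{k-1}}+b_\tau^2g_P .
\]

Let $k=1$. Take $\gamma_Q$ round. Near $s_0$, the metric $g_P$ is close to a collar of a large sphere in constant curvature $-\lambda^2$. Continue it by the complement of a large ball in the given admissible manifold, suitably scaled, and use $dt^2+\cosh^2(\lambda t)g_P$.

In both cases Lemma \ref{lem:funnel} finishes the proof.
\end{proof}

\begin{cor}\label{cor:fill}
A compact connected manifold $V^n$, $n\ge6$, is admissible if $\partial V$ is non-empty and connected and $\pi_1(\partial V)\to\pi_1(V)$ is onto.
\end{cor}

\begin{proof}
The pair $(V,\partial V)$ is $1$-connected. By handle trading \cite{Wa1}, $V$ has a decomposition into handles of index at most $n-2$. Start with $\HH^n$ and apply Lemma \ref{lem:handle}.
\end{proof}

\section{Changing the dimension of the immersion}\label{sec:walls}

\subsection{An ordinary differential equation}
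Let $m\geq4$ and $d\in\{1,2\}$. For $i\leq d$ choose unit vectors $e_i$ and planes in $\RR^m_0$, all mutually orthogonal. Let $\omega_i$ parametrise the unit circle of the $i$-th plane by arc length. A \emph{profile} is a metric $h+\sum e^{2u_\alpha}dy_\alpha^2$ with
\begin{equation}\label{eq:profile}
h=dr^2+b(r)^2\sum_{i=1}^d dx_i^2,\qquad u=v(r)\one+\sum_{i=1}^d\big(\kappa x_ie_i+\rho(r)\omega_i(x_i)\big).
\end{equation}
Here $\kappa\geq0$ is a constant, and the $e_i$ are not needed if $\kappa=0$. We will always have $v'>0$, and we use the height $v$ as the coordinate when profiles are varied or glued.

Put $\nu=\log b$, $q=(\kappa^2+\rho^2)/b^2$, $H=mv'+d\nu'$ and $\mathcal D=\partial_r^2+H\partial_r$. By \eqref{eq:ric}, the tangential Einstein equations are
\begin{equation}\label{eq:ode}
\mathcal Dv=1,\qquad \mathcal D\nu=1-q,\qquad \mathcal D\rho=\rho/b^2 .
\end{equation}
The mixed components vanish. The $rr$-component of $\Ric+g$ is
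\begin{equation}\label{eq:defect}
\mathcal E=H^2-mv'^2-d\nu'^2-d\rho'^2-(m+d-1)+dq,\qquad\text{and}\qquad \mathcal E'=-2H\mathcal E .
\end{equation}
None of this changes if we add to $h$ a flat direction along which $u$ has a constant unit derivative in $\RR^m_0$, orthogonal to the vectors and planes above.

We use the initial data $v=0$, $\rho=\eta\ge0$, $\rho'=0$, together with one of
\begin{enumerate}[(I)]
\item $d=1$, $\kappa>0$, $b=\kappa\sqrt{1+\delta^2}$, $\nu'=0$, $v'=m^{-1/2}$, $\eta\le\kappa\delta$, where $0<\delta\le1$;
\item $d=2$, $\kappa=0$, $b=b_0\le1$, $\nu'=v'=(m+2)^{-1/2}$.
\end{enumerate}
The solution (I) with $\kappa=1$ and $\eta=0$ can be glued at $r=0$ to the linear model, with error $O(\delta^2)$. We call the result the \emph{standard wall}, and use the same name for $d=2$. It is a linear model at low heights, and by Lemma \ref{lem:warp} it is asymptotic to a funnel at large heights. We need solutions which make the opposite transition.

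Let $p=\rho'/\rho$, defined by continuity if $\eta=0$. Then $p'=b^{-2}-Hp-p^2$. Put $H_0=(m+d)/\sqrt m$ and $c_0=1/(4H_0)$. A solution \emph{recollapses} if $\nu'<0$ somewhere. It \emph{escapes} if at some time
\begin{equation}\label{eq:escape}
q<\tfrac12,\qquad \nu'>c_0,\qquad p<c_0,\qquad b>1/c_0 .
\end{equation}
Otherwise it is \emph{critical}. A state is \emph{$\theta$-stationary} if $|q-1|$, $\nu'$, $p$, $\rho'$, $|v'-m^{-1/2}|$ and $1/b$ are less than $\theta$. At such a state the profile can be glued, with error $O(\theta)$, to $g_c$ for $c=\sum(\kappa x_ie_i+\rho\omega_i)$ with $\rho$ constant.

\begin{lem}\label{lem:ode}
\begin{enumerate}[(a)]
\item Recollapse and escape are open and mutually exclusive conditions. Solutions with $\eta=0$ escape. Escaping solutions are asymptotic to funnels.
\item A solution which does not recollapse exists for all $r\ge0$. It satisfies $\nu'>0$ for $r>0$, $b\to\infty$, $q\le15$, $\rho'\le C/b$ and $p\le C/b^2$, with $C=C(m)$. If $b(0)$ is small, then $\rho\le\exp(-b(0)^{-1/3})$ for $r\le\frac14|\log b(0)|$.
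\item For each $\theta>0$ there is $b_*=b_*(m,\theta)$ such that critical solutions are $\theta$-stationary whenever $b\ge b_*$. If $\delta$ is small in terms of $\theta$, any solution (II) which does not recollapse is $\theta$-stationary whenever $q=(1+\delta^2)^{-1}$ and $b$ is large enough.
\end{enumerate}
\end{lem}

\begin{proof}
We always have $\rho'\ge0$. Where $\nu'$ first turns negative, $q\ge1$. From then on $q$ increases and $\nu'$ stays negative. As long as $\nu'\ge0$, the equations $\mathcal D(v-\nu)=q$ and $\mathcal Dv=1$ give
\[
\nu'\le v',\qquad (m+d)^{-1/2}\le v'\le m^{-1/2},\qquad H\le H_0 .
\]
The equation for $\rho$ is linear, so there is no blow-up. The inequalities \eqref{eq:escape} are preserved, since they imply $\nu''\geq\frac12-H_0\nu'$, $p'<c_0^2-p^2$ and $(\log q)'\le2p-2\nu'<0$. This proves the first claim of (a). The second follows from Lemma \ref{lem:warp}.

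Assume that $\nu'\geq0$ everywhere. Since $(\log q)'\ge-2$ and $\nu''\le1-q$, we get $0\le\nu'(r+1)\le2-e^{-2}q(r)$. Hence $q\le15$. The bounds for $\rho'$ and $p$ follow from
\[
(b\rho')'\le4-mv'\,b\rho',\qquad (b^2p)'\le1-(m-1)v'\,b^2p .
\]
Let $\eta>0$. If $b$ were bounded, then $\rho$, and hence $q$, would be unbounded. At a zero of $\nu'$ with $r>0$ we would have $q=1$ and $q'>0$, so that $\nu'$ would become negative. For $r\le\frac14|\log b(0)|+1$ we have $b\le e\,b(0)^{3/4}$. If $b(0)$ is small, this forces $p\ge b(0)^{-1/2}$ on this interval once $r\geq\frac12$. As $\rho(r+1)\le4b(r+1)\le1$, part (b) follows. Along an escaping solution $b$ grows exponentially, so $\rho$ converges and $q\to0$ exponentially. The rest of (a) follows as in Lemma \ref{lem:warp}.

For (c), take solutions which do not recollapse and times $r_i$ with $b(r_i)\to\infty$. Translate $r_i$ to $0$ and pass to a limit. By (b), the limit solves
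\[
q'=-2\nu'q,\qquad\mathcal D\nu=1-q,\qquad\mathcal Dv=1,\qquad 0\le\nu'\le1 .
\]
It is either defined on $\RR$, or starts with $q\le1$, $\nu'=0$ and $v'=m^{-1/2}$. The function $q$ is non-increasing. In the first case also $q\le1$, since otherwise $\nu''$ would have a negative upper bound on a half-line.

If $q\not\equiv1$, then $q\to0$ and $\nu'\to(m+d)^{-1/2}>c_0$, so the approximating solutions escape. Limits of critical solutions therefore have $q\equiv1$, $\nu'\equiv0$ and $v'\equiv m^{-1/2}$. Finally, limits of solutions (II) are defined on $\RR$. If $q(0)=(1+\delta^2)^{-1}$, then $1-q\le\delta^2$ on $(-\infty,0]$. Integrating gives $\nu'(0)=O(\delta^2)$ and $v'(0)=m^{-1/2}+O(\delta^2)$.
\end{proof}

\subsection{Two paths of profiles}

\begin{prop}\label{prop:pulse}
Given $\theta>0$, there are constants $\kappa_1$ and $C_\theta$ with the following property. For all small $\delta$ and all $\kappa_0\in(0,\kappa_1)$ there is a smooth path $P_t$, $t\in[0,1]$, of profiles with $d=1$, $\kappa(t)\in[\kappa_0,\kappa_1]$ and error $O(\theta)$, such that:
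\begin{enumerate}[(a)]
\item $P_t$ is the linear model for $v\le-1$. At large heights it is $g_c$, where $c$ is a helix with $b\ge1/(2\theta)$.
\item Everywhere $b\ge\kappa/2$, $\rho\le C_\theta$ and $|du|_h\le C(m)$.
\item $P_0$ is the linear model and $\kappa(0)=\kappa_1$.
\item $\kappa(1)=\kappa_0$. As $\kappa_0\to0$ with $\delta$ fixed, $P_1$ converges smoothly to the standard wall below every fixed height, in the coordinate $\xi=\kappa_0x$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\kappa_1=b_*(m,\theta)$. Consider the data (I) on the rectangle $\kappa_0\le\kappa\le\kappa_1$, $0\le\eta\le\kappa\delta$. On the side $\eta=0$ the solutions escape. On the side $\eta=\kappa\delta$ they recollapse, because $q(0)=1$, $q'(0)=0$ and $q''(0)>0$. So the compact set of critical data separates these two sides. Every neighbourhood of it therefore contains a smooth path from $\kappa=\kappa_1$ to $\kappa=\kappa_0$.

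Choose the neighbourhood so small that the estimates of Lemma \ref{lem:ode} for critical solutions hold, up to a factor, until $b=2b_*$. This time depends smoothly on the data. There we glue to $g_c$. At $r=0$ we cut off $\rho$ and glue to the linear model. This costs $O(\delta^2+\eta+\eta/\kappa^2)$. The cost tends to $0$ with $\delta$, uniformly in $\kappa\le\kappa_1$: use Lemma \ref{lem:ode}(b) for small $\kappa$, and $\eta\le\kappa\delta$ otherwise. Now (a), (b) and (d) follow from Lemma \ref{lem:ode}, with $\rho'$ bounded by \eqref{eq:defect}.

At the end $\kappa=\kappa_1$, the solution is $\theta$-stationary from the start. By \eqref{eq:ode}, $v''$, $\nu''$, $\rho''$ and $\rho''/\rho$ are $O(\theta)$. We join it to the linear model through the profiles
\[
\rho_s=s\rho,\qquad b_s^2=(\kappa^2+s^2\rho^2)q^{-s},\qquad v_s=sv+(1-s)r/\sqrt m,
\]
which have error $O(\theta)$.
\end{proof}

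Write $\Cl(x)=(e^{ix_1},e^{ix_2})\in\CC^2=\RR^4\subset\RR^m_0$ for the Clifford torus, where $x\in\RR^2=\CC$.

\begin{prop}\label{prop:clifford}
Let $m\ge5$ and $\theta>0$, and let $\delta$ be small. There are arbitrarily large $R_0$ for which there is a path of profiles with $d=2$, $\kappa=0$ and error $O(\theta)$, as follows. Each profile is hyperbolic at low heights and a funnel at large heights. The first is hyperbolic. The last equals $g_{R_0\Cl}$ on an interval of heights, and above this it is the standard wall with $R_0\Cl$ in place of the linear map.
\end{prop}

\begin{proof}
Use (II) with $b_0$ small. By Lemma \ref{lem:ode}(b), solutions which do not recollapse can be glued at $r=0$ to the hyperbolic metric, and solutions with large $\eta$ recollapse. The least $\eta_*$ which does not escape is therefore critical.

For $\eta_1<\eta_*$ close to $\eta_*$, the solution follows the critical one until $b$ is as large as we like, and it reaches $q=(1+\delta^2)^{-1}$ later. At that time it is $\theta$-stationary; let $R_0$ be the value of $\rho$. The path begins with the solutions for $0\le\eta\le\eta_1$.

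From that time on, the solution for $\eta_1$ is close on any bounded interval to the solution of the first two equations in \eqref{eq:ode} with $\rho\equiv R_0$. Both are asymptotic to funnels, uniformly for large $R_0$, so we may cut them off and interpolate between them. Finally, move the initial values $(\nu',v')$ of this upper part linearly to $(0,m^{-1/2})$, and insert an interval of $g_{R_0\Cl}$. By Lemma \ref{lem:warp}, all these profiles can be cut off to funnels.
\end{proof}

\subsection{Modifying a linear model}\label{sec:insert}
Take a linear model with $d=1$ and $c(\xi)=\xi e_1$. Let $t=t(\xi/L)$ have compact support and equal $1$ near $0$. Over the point $\xi$ put the profile $P_t$, with $dx=d\xi/\kappa(t)$ and with $\kappa xe_1$ replaced by $\xi e_1$. By slow variation the error is $O(\theta)$ for large $L$. We call this \emph{inserting $P_t$}. At large heights the new metric is $g_{\tilde c}$, where the curve $\tilde c$ has curvature $O(\theta)$ and equals $c$ outside a compact set.

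\begin{cor}\label{cor:bubble}
Let $d\ge1$ and $m\ge d+3$. A linear model of type $(d,m)$ can be changed on a compact set, with small error, so as to contain an arbitrarily large coordinate box of the model of type $(0,m+d)$. One may instead keep the metric invariant in some of the $y_\alpha$, with compact support in the other variables.
\end{cor}

\begin{proof}
Insert $P_t$ in one direction of $\RR^d$; the bound on $m$ leaves room for the plane of $\omega_1$. Replacing $t$ by $st$ gives modifications for $s\in[0,1]$, which end in curves $\tilde c_s$ of curvature $O(\theta)$. Above the $s$-th modification, return slowly to $c$ through the curves $\tilde c_{s'}$, $s'\le s$. This gives a path of modifications which are compactly supported in $(\xi,v)$ and trivial for $s=0$. Letting $s$ vary slowly cuts them off in any of the other variables.

High above the standard wall, the $\xi$-direction expands at the same rate as the $y_\alpha$, and the gradient of $\xi e_1$ tends to zero. So by Proposition \ref{prop:pulse}(d), the metric contains arbitrarily large boxes arbitrarily close to a linear model of type $(d-1,m+1)$. Make such a box exact by gluing, and repeat inside it.
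\end{proof}

\section{Dimension six}

Let $N$ be even and $\zeta=e^{2\pi i/N}$. The group $G=\ZZ_N$ acts on $S^3\subset\CC^2$ with the orientation-reversing generator $\phi(z,w)=(\zeta z,\bar w)$. It acts freely outside the core of the solid torus $U=\{|z|\le|w|\}$. For $G$-manifolds $Y,Y'$ which contain $U$ and are free outside its core, put
\[
K(Y,Y')=\big((Y\times Y')\setminus\operatorname{int}(U\times U)\big)/G .
\]
This is an orientable $6$-manifold. Its boundary is $E_N=(S^3\times T^2)/G$, where $\phi$ acts as $\zeta$ on $S^3$ and as $-1$ on $T^2$.

\subsection{Replacing a product of two tubes}
Let $a,a'\in\RR^m$ be orthonormal, with $\one$ in their span and $a'_1=0$. Put $A=\sum a_\alpha$, so that $Aa_1=1$, and assume $A>0$. By \eqref{eq:ric}, the data $h=dt^2+ds^2$ and
\begin{equation}\label{eq:axis}
u=sa'+\tfrac2A\log\big(2\cosh\tfrac{At}2\big)\,a+\log\big(\tanh\tfrac{At}2\big)\,(1,0,\dots,0)+u_0
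\end{equation}
define an Einstein metric. For a suitable value of the first component of the constant $u_0$, the $y_1$-circle closes up smoothly at $t=0$. As $t\to\infty$ the metric converges exponentially to a linear model of type $(1,m)$.

Every linear model of type $(1,m)$ arises in this way. So it can be ended along a level set of $u_1$ by collapsing the $y_1$-circle; we call this an \emph{axis}. The same holds, with small error, for $g_c$ if $c$ is a curve whose direction varies slowly. Indeed, the level set then has small geodesic curvature, and we use \eqref{eq:axis} in Fermi coordinates with slowly varying $a$ and $a'$.

Omitting $s$ and taking $a$ parallel to $\one$ gives a complete Einstein metric on $\RR^2\times T^j$. We call it a \emph{tube}. It is the solution of \eqref{eq:warp} with $k=2$ and $\tau=0$, and it is hyperbolic for $j=1$.

\begin{prop}\label{prop:tubes}
Let $V$ be admissible with $\partial V=E_N\times T^j$, $j\ge0$. Fix tube metrics with rectangular cores on the interiors of $U\times T^j$ and $U$. Then the interior of $V$ has a metric with small error which equals the $G$-quotient of their product outside a compact set. It contains an arbitrarily large hyperbolic ball.
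\end{prop}

\begin{proof}
Let $m=4+j$. Let $y_1,y_2$ be the two meridian angles and $y_3,y_4$ the coordinates on the two cores of $U$. All diagonal metrics below are $G$-invariant, and $G$ acts freely as long as only one meridian is collapsed. We suppress the quotient.

Away from its axes, the product is asymptotic to $g_{c_0}$ for a straight line $c_0(\xi)$. It ends in an axis for $y_1$ when $\xi\ll0$, and in an axis for $y_2$ when $\xi\gg0$. We compare it with the linear model of $c(\xi)=\xi e$, where $e=(0,0,1,-1,0,\dots)/\sqrt2$. In that model, axes for $y_1$ and $y_2$ lie at constant heights. Place a standard wall far above these heights.

\emph{Step 1.} We construct a manifold $I\supset V$ with small error, made of a compact part and three standard pieces. Above some height $T$, it is the standard wall for all $\xi\in\RR$. For $\xi\ll0$, it is the standard wall above an axis for $y_1$. For $\xi\gg0$, it is the standard wall above an axis for $y_2$.

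Let $Q_1,Q_2\subset\partial V$ be the flat submanifolds on which the two meridians collapse. Their complement is $\RR\times T^m/G$. As in Lemma \ref{lem:handle}, attach the disc bundles over $Q_i\times[0,\infty)$ to $V$. Far along the first of these, the metric solves \eqref{eq:warp} with $\tau=0$ over a flat core. We may deform this core slowly, first through flat diagonal metrics and then to the almost flat metric
\[
b_*^2\,d\xi^2+b_1(0)^2\sum_{\alpha\ne1}e^{2\xi e_\alpha}dy_\alpha^2,\qquad b_*\text{ large}.
\]
Now consider
\[
dt^2+f^2dy_1^2+b_1^2\sum_{\alpha\ne1}e^{2\xi e_\alpha}dy_\alpha^2+b_2^2\,d\xi^2 .
\]
By \eqref{eq:ric}, its Einstein equations are \eqref{eq:warp} with $k=2$, $\tau_1=0$ and $\tau_2=1$. For $b_2(0)=b_*$, the solution is close to the metric just obtained. For $b_2\equiv1$, it is \eqref{eq:axis}.

Decrease $b_2(0)$ to $\sqrt{1+\delta^2}$. Then use \eqref{eq:axis} with $b_2$ held at this value for $t\le t_0$, which costs $O(\delta^2)$, and solve \eqref{eq:warp} for $t\geq t_0$. Increase $t_0$ from $0$ to the position of the standard wall. By Lemma \ref{lem:warp}, this compact path of metrics can be cut off to funnels. Traverse it slowly in $\xi$, and do the same for $Q_2$. Lemma \ref{lem:funnel} now gives $I$.

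\emph{Step 2.} Insert $P_t$ into the model of $\xi e$ as in Section \ref{sec:insert}, at the height of the standard wall. Take $\kappa_0$ so small that $P_1$ is close to that wall up to height $T+1$. Then take $L$ so large that $t=1$ over the compact part of $I$. Below height $T+1$, glue in $I$. The result differs from the linear model with its two axes only over a bounded interval $J$.

\emph{Step 3.} Extend the segment $Je$ to a curve $c$ with slowly varying direction which follows $c_0$ outside a compact set. Outside $J$ use $g_c$, with an axis for $y_1$ on the left and an axis for $y_2$ on the right. At large heights the metric is $g_{\tilde c}$, where $\tilde c$ has small curvature. As $\dim\RR^m_0\geq3$, this curve is regularly homotopic to $c_0$ with compact support. Apply Lemma \ref{lem:homotopy}, starting above all axes over the support. Outside a large compact set the metric is now as close as we like to the product, and we glue it to the product. Topologically we have only added a collar to $V$.
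\end{proof}

\subsection{An embedding into the six-sphere}

\begin{prop}\label{prop:embed}
For a suitable $N$, the manifold $K=K(S^3,S^3)$ embeds in $S^6$. The complement $V_6$ can be chosen so that $\pi_1(E_N)\to\pi_1(V_6)$ is onto.
\end{prop}

\begin{proof}
\emph{Homology.} The manifold $K$ is homotopy equivalent to
\[
\big((S^1\times S^3)\cup(S^3\times S^1)\big)/G,\qquad S^1=\{w=0\} .
\]
Each of the two pieces is the mapping torus of an orientation-reversing map of $S^3$. They meet in a torus, whose first homology embeds with cokernel $\ZZ_N$ in the sum of theirs. Hence
\[
\pi_1K=\ZZ_N,\qquad H_2K=0,\qquad H_3K=\ZZ\oplus\ZZ_2^2,\qquad H_iK=0\ \text{ for }i\ge4 .
\]
By duality, $H_3(K,E_N)=\ZZ$, and this group maps onto $H_2E_N$. The fibre $T^2$ of $E_N\to S^3/G$ meets the zero section once. So $H_3(K,E_N)\cong H_2E_N=\ZZ[T^2]$. The kernel of $H_1E_N\to H_1K$ is the subgroup $\pi=\ZZ_2^2$ generated by the loops in $T^2$.

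\emph{A first filling.} Let $E$ be the mapping torus of $-1$ on $T^2$. Its suspension flow is a circle action, and $E_N$ is the associated $E$-bundle over $S^2$ with Euler number $N/2$. Attach a $2$-cell to $E$ along the zero section. Then kill $\pi_i$ for $i\ge3$ by cells of dimension at least four. This gives a map $E\to B$ with
\[
\pi_1B=\pi,\qquad H_2B=\ZZ[T^2],\qquad H_3B\text{ generated by }[E].
\]
The universal cover of $B$ is a $K(\pi_2B,2)$ with $\pi_2B$ finitely generated. So $\Omega_5^{\rm Spin}(B)$ is finite.

Compare the two maps $S^1\times E\to B$ given by the action and by the projection. They agree on $E$ and on fundamental groups. The only obstruction to a homotopy relative to $E$ therefore lies in $H^1(E;\pi_2B)$, and it is additive under iteration of the action.

This obstruction is torsion. Indeed, $\pi_2B\otimes\mathbb Q$ is a sum of characters of $\pi$. A non-trivial character is non-trivial on $T^2$, so it has no cohomology on $E$. The trivial part is $H_2(B;\mathbb Q)$. There the obstruction is the class of the torus swept out by the zero section, and this vanishes because the zero section is an orbit.

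Consequently, $E\to B$ extends over $E_{N_0}$ for some $N_0$, which we take divisible by $4$. Then $E_{N_0}$ is spin, since $w_2$ is the square of the sign character of $\ZZ_{N_0}$. The manifold $E_{iN_0}$ is a fibre sum of $i$ copies of $E_{N_0}$, and is spin bordant over $B$ to their disjoint union. So for some $N=iN_0$, it bounds a spin manifold $V$ over $B$. By surgery below the middle dimension, we may assume that $V\to B$ is $3$-connected.

\emph{The middle dimension.} Let $X=K\cup V$. By the above, van Kampen's theorem and the Mayer--Vietoris sequence, $X$ is $2$-connected. The map $H_3(X,V)=H_3(K,E_N)\to H_2V$ is injective, so $H_3V\to H_3X$ is onto. The class $[E]\in H_3E_N$ is torsion, because its dual is pulled back from $S^3/G$. It therefore vanishes in the free group $H_3X$. The exact sequence $\pi_3V\to H_3V\to H_3B$ now shows that $\pi_3V\to H_3X$ is onto.

Let $\Lambda$ and $\mu$ be Wall's intersection and self-intersection forms on $\pi_3V$ \cite[Theorem 5.2]{Wa2}. Every element of $\pi$ is its own inverse. So $\Lambda$ is an alternating bilinear form over $\ZZ[\pi]$, and $\mu$ takes values in $\ZZ_2[\pi]$ modulo the constants.

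If $H_3X\ne0$, choose $x,y\in\pi_3V$ with $x\cdot y=1$ in $X$. Represent $\mu(x)$ by an element of augmentation zero. Choose $a\in\ZZ[\pi]$ of augmentation zero with $a\equiv\mu(x)\Lambda(x,y)$ modulo $2$. In $\ZZ_2[\pi]$, the square of an element equals its augmentation. Hence
\[
\mu(x+ay)=\mu(x)+a^2\mu(y)+a\Lambda(x,y)=0 .
\]
So after replacing $x$ by $x+ay$, we can represent it by an embedded $3$-sphere in $V$, which has trivial normal bundle.

Surgery on this sphere preserves $\pi_1V$, keeps $X$ $2$-connected, and lowers the rank of $H_3X$ by two. If $z\in\pi_3V$ and $x\cdot z=0$, then $\Lambda(x,y)z-\Lambda(x,z)y$ has the same class in $X$ as $z$. It is $\Lambda$-orthogonal to $x$, so it can be moved off the sphere. Thus $\pi_3V\to H_3X$ is still onto after the surgery. By induction $X$ becomes a homotopy sphere, which is $S^6$ by \cite{KM}.
\end{proof}

We fix this $N$ from now on.

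\subsection{Three-manifolds with a wide tube}
Let $\mathcal C^k$ denote the quotient of a horoball in $\HH^k$ by a cyclic group of horospherical translations. We take the horoball so small that the closed horocycles are shorter than a fixed small constant.

\begin{lem}\label{lem:three}
There is a sequence of integral homology $3$-spheres $Y$, with $G$-invariant metrics whose errors tend to zero, such that:
\begin{enumerate}[(a)]
\item There is an equivariant map $Y\to S^3$ which is a diffeomorphism over $U$ and a homology equivalence over its complement. The metric on $U$ is part of a fixed tube, and its radius tends to infinity.
\item Outside $U$, any given compact subset of $\mathcal C^3$ eventually embeds isometrically in $Y$. Its closed horocycle $\alpha$ and $\phi\alpha$ normally generate $\pi_1Y$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathrm{Kl}$ be the Klein bottle, with group $\langle x,y\mid xyx^{-1}=y^{-1}\rangle$. By \cite{My2}, the class $x^2y$ in $\mathrm{Kl}\times(0,1)$ contains a knot whose complement is hyperbolic of finite volume. For odd $p$, pass to the cover $T^2\times(0,1)$ with group $\langle x^{pN},y^{pN+1}\rangle$. The element $x^p$ acts on it as a free isometry $\phi$ of order $N$. Since $pN/2$ and $pN+1$ are coprime, the knot lifts to exactly two knots $k_\pm$, and $\phi$ exchanges them.

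Fill the two ends with meridians $x^{pN}$ and $y^{pN+1}$. This gives $S^3$ with the given action. The knots $k_\pm$ have linking number zero, because $\phi$ reverses orientation. So $+1$-surgery on $k_+$ and $-1$-surgery on $k_-$ produce a homology sphere $Y$.

A Seifert surface for the image of $k_+$ in $S^3/\langle\phi^2\rangle=S^3$ lifts to one for $k_+$. The surgery slope therefore projects to the meridian plus $N/2$ longitudes, which is primitive. Hence $G$ extends freely over the two new solid tori. The complement of $U$ in $Y$ is a homology circle. Its quotient has first homology $\ZZ$, generated by $x^p$. This gives an equivariant map to $S^1\times D^2$ extending the identity of the boundary, and so the map in (a).

Let $p\to\infty$. The lengths of all four filling slopes tend to infinity, so hyperbolic tubes can be glued equivariantly into the cusps with errors tending to zero. The tori at the two ends are rectangular and their shapes converge, which completes (a). At $k_\pm$, the meridian has fixed length while the area of the cusp torus tends to infinity. Gluing at a slowly increasing depth gives the regions in (b), with $\alpha$ the meridian of $k_+$. Killing the meridians of $k_\pm$ gives a quotient of $\pi_1S^3$.
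\end{proof}

\begin{defin}
Statement $(*_l)$ is the following. Given $\eps>0$ and a compact subset $\Omega$ of $\mathcal C^3\times\HH^{l-3}$, there is an $\eps$-Einstein $l$-manifold $F$ which bounds a compact contractible manifold. It contains, disjointly, a hyperbolic ball of radius $1/\eps$ and at most two isometric copies of $\Omega$, whose closed horocycles normally generate $\pi_1F$.
\end{defin}

If $S^l$ is admissible, then $(*_l)$ holds with no copy of $\Omega$.

\begin{proof}[Proof of Theorem \ref{thm:six} and of $(*_6)$]
By Corollary \ref{cor:fill}, $V_6$ is admissible. Apply Proposition \ref{prop:tubes} to it, and then choose $Y$ far out in the sequence of Lemma \ref{lem:three}. This gives an $\eps$-Einstein metric on $F=K(Y,Y)\cup V_6$ with a large hyperbolic ball.

By Lemma \ref{lem:three}(a), the natural map $F\to K(S^3,S^3)\cup V_6=S^6$ is a homology equivalence. The kernel of $\pi_1K(Y,Y)\to\pi_1K(S^3,S^3)$ is $\pi_1Y\times\pi_1Y$. It is normally generated by the loops $\alpha$ in the two factors, and hence so is $\pi_1F$. The tube in $Y$ contains large hyperbolic balls which are disjoint from their translates under $G$. Their products with the regions in Lemma \ref{lem:three}(b) give the two copies of $\Omega$. Finally, every homology $6$-sphere bounds a contractible manifold \cite{Ke,KM}.
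\end{proof}

\section{Products with a surface}\label{sec:surface}

We now prove Theorem \ref{thm:surface}. Cut two copies of the torus $\CC/2\pi\ZZ^2$ along the same slit and glue them crosswise. This gives a surface $\Sigma_0$ of genus two, on which the holomorphic form $dw$ has two simple zeros. For $D\ge2$, let $\Sigma\to\Sigma_0$ be the cover induced by $\CC/2\pi D\ZZ^2$. It has genus $D^2+1$, and $w:\Sigma\to\CC/2\pi D\ZZ^2$ is a branched double cover.

We prove the theorem for every slit and all sufficiently large $D$. If the slit is short, the curve around it is homotopic to an arbitrarily short hyperbolic geodesic. Two of its lifts $\beta_1,\beta_2\subset\Sigma$ have the same length as this geodesic, are disjoint, and together do not separate $\Sigma$.

\begin{lem}\label{lem:vortex}
For large $D$ there is a path of pairs $(\sigma,c)$ on $\Sigma$, with $c:\Sigma\to\RR^4$, along which the quantities \eqref{eq:err} are small. It joins $(g_\Sigma,0)$ to $(|dc|^2,c)$ for an immersion $c$ with small second fundamental form.
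\end{lem}

\begin{proof}
Choose a holomorphic form $\omega$ on $\Sigma_0$ which has no common zero with $dw$. Choose a smooth function $\varphi:\Sigma_0\to\CC$ with $d\varphi=\omega$ near the zeros of $dw$. The equation
\[
(K_\sigma+1)\sigma=t^2|dw|^2+s^2|\omega|^2
\]
has the form $-\Delta\psi+e^{2\psi}=1+f$, with $f\geq0$, for $\sigma=e^{2\psi}g_{\Sigma_0}$. By sub- and supersolutions it has a unique solution. This solution is smooth in $(t,s)$ and satisfies $\sigma\ge g_{\Sigma_0}$. We first raise $t$ from $0$ to a large value, and then raise $s$ from $0$ to $t^{3/4}$.

On a fixed $w$-disc avoiding the zeros, write $\sigma=e^{2\psi}t^2|dw|^2$. Then
\[
-t^{-2}\Delta_w\psi+e^{2\psi}\ge1,\qquad\psi\ge-C\log t .
\]
For large $t$, comparison with $-1-C'|w|^2\log t$ gives $\psi\ge-1$ at the centre. For the locally defined map $(tw,s\varphi)$, the quantities \eqref{eq:err} vanish near the zeros. Elsewhere they are $O((s+s^2)/t^2)$, which is small.

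Let $n_1=(e^{i\operatorname{Re}w/D},0)$ and $n_2=(0,e^{i\operatorname{Im}w/D})$, and put
\[
c=tD\,\Cl(w/D)+s\big((\operatorname{Re}\varphi)n_1+(\operatorname{Im}\varphi)n_2\big).
\]
This map is defined on $\Sigma$. As $D\to\infty$, it converges locally to $(tw,s\varphi)$ up to Euclidean motions.

At the end of the path, the second fundamental form of $(tw,s\varphi)$ is $O(t/s^2)$. So is that of the holomorphic curve with differential $(t\,dw,s\omega)$. Hence the metrics $|dc|^2$ and $\sigma_*=t^2|dw|^2+s^2|\omega|^2$ have small curvature, and they are $C^2$-close. By the maximum principle, $|\sigma/\sigma_*-1|\le\sup|K_{\sigma_*}|$, so $K_\sigma$ is small too. Interpolate the logarithm of the conformal factor from $\sigma$ to $\sigma_*$, and then interpolate linearly to $|dc|^2$.
\end{proof}

The next lemma passes from a funnel to a metric $g_c$ over $\Sigma$. Away from the branch points of $w$, Proposition \ref{prop:clifford} does this. Near them we change to a different flat coordinate by means of Proposition \ref{prop:pulse}.

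\begin{lem}\label{lem:convert}
Let $m\ge5$ and let $e$ be an even integer. There are a metric $\sigma_0$ on $\Sigma$ and heights $v_-<v_+$ such that, for all large integers $L$, the manifold $\{v\geq v_--1\}\times\Sigma\times\RR^m$ has a metric $h+\sum e^{2u_\alpha}dy_\alpha^2$ with small error and the following properties.
\begin{enumerate}[(a)]
\item For $v\le v_-$, it is $(m+2)dv^2+e^{2v}(L^2\sigma_0+|dy|^2)$.
\item For $v\ge v_+$, it is $g_c$ for an immersion $c:\Sigma\to\RR^4$ with small second fundamental form and normal Euler number $e$.
\item The function $u-v\one$ is bounded independently of $L$.
\end{enumerate}
\end{lem}

\begin{proof}
We use two paths from Proposition \ref{prop:pulse}: a path $P_t$ with $m$ fibre directions and parameter $\theta$, and a path $\hat P_t$ with $m+1$ fibre directions and parameter $\hat\theta$. The constants are chosen in the order
\[
\theta,\quad \hat\theta\ll\theta/C_\theta,\quad \delta,\quad R_0\gg(C_\theta+C_{\hat\theta})/\theta,\quad T_1,\quad T_2,\quad\hat\kappa_0,\quad\kappa_0,\quad L .
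\]
All parameters below are smooth functions on $\Sigma$ which do not depend on $L$, while lengths on $\Sigma$ are proportional to $L$. So they vary slowly.

Near each branch point choose a coordinate $z=z_1+iz_2$, $|z|\le6$, in which $dw$ is a constant multiple of $z\,dz$. Let $B$ be the least number with $B\hat\kappa_0|dz/dw|\ge R_0$ on $1\le|z|\le6$. Put $A=\hat\kappa_1/\kappa_0$ and
\[
x_1=ABLz_1,\qquad x_2=BLz_2,\qquad c=R\,\Cl(Lw).
\]
Here $R\ge R_0$ is a function which equals $R_0$ outside the discs. On $1\le|z|\le5$ it equals $B\varkappa|dz/dw|$, for a function $\varkappa(|z|)\geq\hat\kappa_0$ specified below. There, as $L\to\infty$,
\[
|dc|^2=(1+o(1))\big((\varkappa/A)^2dx_1^2+\varkappa^2dx_2^2\big).
\]

On the annulus, let $e_1,e_2$ be the unit vectors along $\partial_{x_1}\Cl(Lw)$ and $\partial_{x_2}\Cl(Lw)$. They are the standard tangent frame of the Clifford torus, rotated by $\arg z$ plus a constant. Let $e_3,e_4$ be its standard normal frame rotated by $j\arg z$, where $j$ is odd. The derivatives of this frame with respect to $|dc|^2$ are $O(1/R_0)$.

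We will use $c$ in place of the linear term of a profile, and this frame in place of a constant one. By \eqref{eq:ric} and Proposition \ref{prop:pulse}(b), this adds an error $O((C_\theta+C_{\hat\theta})/R_0)$, \emph{independently of $\kappa_0$ and $\hat\kappa_0$}. We now describe the metric, moving towards the centre of each disc.

\emph{Outside the discs.} Use the last profile of Proposition \ref{prop:clifford}, with $x=Lw$, up to its interval of $g_c$. Continue with $g_c$. Place this transition far below height $0$.

\emph{On $5\le|z|\le6$.} Still below height $0$, insert a slow dilation from the radius $R_0$ to the radius $R$. This is kept on the next two annuli.

\emph{On $4\le|z|\le5$.} Let $t$ run from $0$ to $1$ and put $\varkappa=A\kappa(t)$. Insert $P_t$ at height $0$ in the variable $x_1$, with $\omega_1$ in the plane of $e_3,e_4$. The variable $x_2$ is an added flat direction. At the inner boundary, $\varkappa=\hat\kappa_1$.

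Let $T_1$ be large. Between $T_1$ and a height $T_3$, the metric is now close to a linear model of type $(1,m+1)$, with $x_1$ as an additional fibre direction. We can make $T_3$ as large as we like by taking $\kappa_0$ small.

\emph{On $3\le|z|\le4$.} Let $t$ run from $0$ to $1$ again and put $\varkappa=\hat\kappa(t)$. Between the heights $T_1$ and $T_3$, insert $\hat P_t$ in the variable $x_2$, again using the plane of $e_3,e_4$. Its top is a helix in the span of $e_2,e_3,e_4$, whose tangent makes an acute angle with $e_2$. Let $f_3,f_4$ be the images of $e_3,e_4$ under the minimal rotation taking $e_2$ to this tangent.

Above $T_3$, keep the upper part of $P_1$, with its circle in the plane of $f_3,f_4$. The first two derivatives of $f_3,f_4$ along the helix are $O(\hat\theta)$, so this adds an error $O(C_\theta\hat\theta)$. As $\varkappa$ decreases, the $x_1$-direction becomes shorter. We compensate by lengthening the linear model at $T_3$. The term $\kappa x_1e_1$ has negligible gradient at these heights, so its change does no harm.

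From now on $\varkappa=\hat\kappa_0$, so that $R\le6R_0$. The parameters of the profiles above height $T_2$ are kept constant.

\emph{On $2\le|z|\le3$.} Let $\hat\kappa_0$ be small in terms of $T_2$. Up to a small change, the metric below $T_2+1$ then consists of four parts: the initial transition, a dilation by a factor at most $6$, a standard wall in $x_1$ at height $0$, and a standard wall in $x_2$ near $T_1$. Above these it is a funnel. Move the initial transition up, so that none of these data depends on $\kappa_0$ or $\hat\kappa_0$.

We deform this lower part. First lower the second wall to height $0$, using \eqref{eq:warp} with one function $b_i$ for each of the two directions. The result is the standard wall with $d=2$, which does not depend on a choice of directions. Next shrink the dilation away. Then run the path of Proposition \ref{prop:clifford} backwards, to the hyperbolic profile.

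Each metric on this path can be cut off to a funnel over a metric
\begin{equation}\label{eq:cross}
L^2\sigma+\sum_\alpha e^{2\rho\Cl(Lw)_\alpha}dy_\alpha^2 ,
\end{equation}
where $(\sigma,\rho)$ lies in a compact set determined by the constants up to $T_1$. So for large $T_2$ we can return $(\sigma,\rho)$ slowly to its original value below height $T_2$. At the inner boundary, the lower part is a funnel with slowly varying $(\sigma,\rho)$, and $\rho=0$ at low heights.

\emph{On $|z|\le2$.} Extend $R\geq R_0$ smoothly over the disc. Extend the path $(\sigma,\rho)$ too, so that it ends at the constant coefficient metric in $z$ and at $\rho=R$. This only requires a further increase of $T_2$. The frame $e_1,\dots,e_4$ also extends. Indeed, the Clifford frame at $Lw$ is defined on the whole disc, and the loop of rotations by $(\arg z,j\arg z)$ is contractible in $SO(4)$ because $j$ is odd.

Above $T_2$, use the same formulas as before. The map $c$ is no longer an immersion, and $e_1,e_2$ are no longer tangent to it. But for large $T_2$ both directions of $\Sigma$ have been stretched by a large factor. So the derivatives of $c$ are negligible in \eqref{eq:ric}.

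This gives (a) and (c). At large heights, the metric is close to $g_{\tilde c}$, where $\tilde c$ is the sum of $c$ and the two circular terms. Its second fundamental form is $O(\theta)$, and we glue to $g_{\tilde c}$. On the discs, linear interpolation takes $\partial_{x_1}\tilde c$ to $e_1$, and then $\partial_{x_2}\tilde c$ to $e_2$, through independent pairs. So the normal bundle of $\tilde c$ is framed by $e_3,e_4$ on the discs, and by the Clifford normal frame outside them. Its Euler number is, up to sign, the sum of the integers $j$. The number of branch points is even and positive, so every even value occurs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surface}]
Immersions of $\Sigma$ in $\RR^4$ are classified up to regular homotopy by their normal Euler number, which is even \cite{Hi}. Choose $e$ in Lemma \ref{lem:convert} to match the immersion of Lemma \ref{lem:vortex}. Above the metric of Lemma \ref{lem:convert}, apply Lemma \ref{lem:homotopy}. Then traverse the path of Lemma \ref{lem:vortex} slowly backwards in \eqref{eq:gc}.

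Replace $dy_\alpha$ by $L\vartheta_\alpha$, where $(\vartheta_\alpha)$ is an orthonormal coframe of $(S,\gamma)$. The structure functions of the resulting orthonormal frame are $O(L^{-1}e^{-v+3|u-v\one|})$. They are small below $v_+$ by Lemma \ref{lem:convert}(c). They are small above $v_+$ if the two slow deformations start high enough. The same holds for their derivatives. So the error is still small, and the end is the required product.

Near $v_-$, the metric is part of the funnel over $(\Sigma\times S,\sigma_0+\gamma)$, and this part moves to infinity as $L\to\infty$. By Corollary \ref{cor:fill} and Lemma \ref{lem:funnel}, it can be filled in by $V$. Note that this filling may contain an arbitrarily large hyperbolic ball.
\end{proof}

\section{Surgery on a short loop}

Let $n\ge8$, and let $g_\ell$ be the solution of \eqref{eq:warp} on $T^2\times\RR^{n-2}$ with $k=n-2$ and $\tau=0$. We take its core to be a rectangular torus with sides $\ell$ and $\ell/\eta$.

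\begin{lem}\label{lem:hole}
There is $\eta>0$ with the following property. Perform surgery on the short circle of the core. The resulting manifold has metrics which equal $g_\ell$ at distance at least $1$ from the core, and whose errors tend to zero as $\ell\to0$.
\end{lem}

\begin{proof}
Let $\mathcal B=\delta+\frac12d\tr$ be the Bianchi operator and $\Delta_L$ the Lichnerowicz Laplacian. At a Ricci-flat metric, $D\Ric=\frac12\Delta_L-\delta^*\mathcal B$ and $\mathcal B\Delta_L=\nabla^*\nabla\mathcal B$.

The Riemannian Schwarzschild metric on $\RR^2\times S^{n-2}$ is Ricci-flat. It is asymptotic to $(\RR/\ZZ)\times\RR^{n-1}$ at the rate $r^{3-n}$. Cut it off at $r\sim\eta^{-1/2}$ and glue it into $(\RR/\ZZ)\times(\RR/\eta^{-1}\ZZ)\times\RR^{n-2}$. This performs the surgery. Extend $r\geq1$ as the distance from the bolt plus one. We work with tensors invariant under $O(2)\times\ZZ_2\times O(n-2)$, in H\"older spaces $C^{k,\alpha}_{-s}$ with weight $r^{-s}$, taken on local covers.

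We claim that for $s\in\{1,3\}$ and small $\eta$, the operator $\Delta_L:C^{2,\alpha}_{-s}\to C^{0,\alpha}_{-s-2}$ has a uniformly bounded inverse. Since $0<s<n-4$, it is Fredholm of index zero, and $|x|^{-s}$ is a barrier on the flat region $|x|\geq1/\eta$ of $\RR^{n-2}$. If the estimate failed, rescaling would give a non-zero tensor $k=O(r^{-s})$ with $\Delta_Lk=0$. It would be defined on the Schwarzschild manifold, or on $\RR^{n-1}$ or $S^1\times\RR^{n-2}$ with a point removed.

In the two flat cases the singularity is removable, and the maximum principle gives $k=0$. In the Schwarzschild case $k=O(r^{3-n})$. The form $\mathcal Bk$ is harmonic and decays, so it vanishes and $D\Ric(k)=0$. By \cite{IK}, a regular, decaying, static solution of this equation is a gauge transformation in each spherical harmonic of degree at least two. Degree one is excluded by symmetry. In degree zero the same holds by Birkhoff's theorem, because the length of the circle fixes the mass. The vector fields involved decay, and they are harmonic since $\mathcal Bk=0$. So they vanish, and the claim follows.

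The Ricci tensor of the glued metric $g$ tends to zero in $C^{0,\alpha}_{-5}$ as $\eta\to0$. So for a small $\eta$, which we now fix, there is a small $k\in C^{2,\alpha}_{-3}$ such that $g_*=g+k$ satisfies
\[
\Ric(g_*)+\delta^*_{g_*}\mathcal B_gk=0 .
\]
By the Bianchi identity, $X=\mathcal B_gk$ solves $\nabla^*\nabla X=\Ric(g_*)X$. The coefficient on the right is small, so $X=0$ by the corresponding estimate for the rough Laplacian. Thus $g_*$ is Ricci-flat.

In equivariant harmonic coordinates, $g_\ell=g_{\rm flat}+H+O(|x|^4)$, where $H$ is quadratic in $x$, $\mathcal BH=0$ and $\frac12\Delta_LH=-g_{\rm flat}$. Transfer $H$ to the end of $g_*$. There $\frac12\Delta_LH+g_*=O(r^{-3})$. The claim for $s=1$ gives $h=H+O(r^{-1})$ with $\frac12\Delta_Lh=-g_*$. The form $\mathcal Bh=O(r^{-2})$ is harmonic, hence zero. So $D\Ric(h)=-g_*$.

The metric $\ell^2(g_*+\ell^2h)$ therefore has error $O(\ell^2r^2)$ for $r\le2\ell^{-1/2}$. At $r\sim\ell^{-1/2}$, it differs from $g_\ell$ by $O(\ell^{3/2})$ on the length scale $\ell^{1/2}$. Gluing there costs $O(\ell^{1/2})$.
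\end{proof}

\begin{prop}\label{prop:surgery}
Let $n\ge8$. Let $\alpha$ and $\beta$ be the closed horocycles of the outer factors of $\mathcal C^3\times\HH^{n-5}\times\mathcal C^2$. After surgery on a loop in the class $\alpha\beta$, this manifold has a metric with small error which equals the product metric outside a compact set.
\end{prop}

\begin{proof}
The product $\HH^3\times\HH^{n-5}\times\HH^2$ is a linear model of type $(2,n-3)$. Let $y_1,y_2$ be the directions of $\alpha,\beta$. Apply Corollary \ref{cor:bubble}, keeping the metric invariant in $y_1$ and $y_2$. We obtain an arbitrarily large box in the funnel over a flat $T^2\times\RR^{n-3}$. The two periods are still free, and we choose their ratio so that $\alpha,\beta$ span a square in this funnel.

Take $T^2\times\RR^{n-2}$ with the metric $g_1$, identifying its short circle with $\alpha\beta$. By Lemmas \ref{lem:handle} and \ref{lem:funnel}, we can join it to the funnel by a $1$-handle times $T^2$ and then restore the original funnel further out. This modification is $T^2$-invariant and compactly supported, and it does not change the manifold. It fits into the box if the box was chosen large enough.

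Now multiply both periods by a small $\ell$. This does not change the error, and it places the support inside the given horoballs. Finally apply Lemma \ref{lem:hole}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We show that all connected manifolds in Theorem \ref{thm:main} are admissible.

\begin{prop}\label{prop:step}
Let $l\ge6$ and assume $(*_l)$. Then every closed, connected, orientable manifold $M$ of dimension $n=l+2$ is admissible.
\end{prop}

\begin{proof}
Fix $\eps$ and a modification as in Proposition \ref{prop:surgery}. Let $\Omega$ be a compact neighbourhood of the projection of its support to $\mathcal C^3\times\HH^{l-3}$. There is a number $i\le2$ such that $(*_l)$ holds with exactly $i$ copies of $\Omega$, for arbitrarily small errors and large balls.

Let $S=S^1\times S^{l-2}$, which is parallelizable. Choose $\Sigma$ as in Section \ref{sec:surface}, with large genus. Take $\beta_1,\beta_2$ so short that their collars contain, up to a small change, the required part of $\mathcal C^2$.

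Let $M'$ be the connected sum of $M$ with $i$ copies of $S^1\times S^{n-1}$. The surface $\Sigma$ bounds a handlebody in whose fundamental group $\beta_1,\beta_2$ are part of a free basis. So there is an embedding $D^l\times\Sigma\subset M'$ which is onto on fundamental groups and takes $\beta_1,\dots,\beta_i$ to the new generators. Let
\[
V=\big(M'\setminus(D^l\times\Sigma)\big)\cup\big(((S^1\times D^{l-1})\setminus D^l)\times\Sigma\big),
\]
where we remove the interiors of the discs. Then $\partial V=S\times\Sigma$, and $\pi_1(\partial V)\to\pi_1V$ is onto. Give $V$ the metric of Theorem \ref{thm:surface}, with a large hyperbolic ball.

Build an $l$-ball from $S^1\times D^{l-1}$ and a cancelling $2$-handle. By Lemmas \ref{lem:handle} and \ref{lem:funnel}, it has a metric with small error and a funnel over the round sphere, which contains the part of the funnel over $S$ needed for $V$. Choose $F$ from $(*_l)$ with so large a hyperbolic ball that this metric can be glued in its place.

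In $F\times\Sigma$ we now replace $S^1\times D^{l-1}\times\Sigma$ by $V$. This gives a metric with small error on
\[
M_F=\big(M'\setminus(D^l\times\Sigma)\big)\cup\big((F\setminus D^l)\times\Sigma\big).
\]
Let $\alpha_1,\dots,\alpha_i$ be the horocycles in $F$. By Proposition \ref{prop:surgery}, we can perform surgery on the loops $\alpha_k\beta_k$. We obtain an $\eps$-Einstein manifold $X$, and it remains to identify $X$ with $M$.

The group $\pi_1M_F$ is the pushout of $\pi_1M'$ and $\pi_1F\times\pi_1\Sigma$ over $\pi_1\Sigma$. The relations $\alpha_k=\beta_k^{-1}$ make the $\alpha_k$ central in the image of $\pi_1F$. They normally generate this image, so it is abelian. It is also perfect, hence trivial. Thus the $\beta_k$ die as well, and $\pi_1X=\pi_1M$.

Let $Z$ be contractible with boundary $F$. Regard it as a cobordism relative to the boundary from $D^l$ to $F\setminus D^l$. Its product with $\Sigma$ gives a cobordism from $M'$ to $M_F$, into which the inclusion of $M'$ is a simple homotopy equivalence. Precede it by the $1$-handles leading from $M$ to $M'$, and follow it by the $2$-handles leading from $M_F$ to $X$. The $\alpha_k$ are null-homotopic in $Z$, so these handles cancel homotopically. Hence the inclusion of $M$ in the total cobordism is a simple homotopy equivalence. The inclusion of $X$ is an isomorphism on $\pi_1$. By duality and the $s$-cobordism theorem, $X$ is diffeomorphic to $M$.
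\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for orientable $M$ of even dimension]
Start with $(*_6)$ and apply Proposition \ref{prop:step} repeatedly. At each stage $S^{l+2}$ is admissible, which gives $(*_{l+2})$.
\end{proof}

For the remaining cases we need handles of index $n-1$.

\begin{lem}\label{lem:top}
For $n\ge9$, the conclusion of Lemma \ref{lem:handle} also holds for handles of index $n-1$. Hence every compact connected $n$-manifold with non-empty boundary is admissible.
\end{lem}

\begin{proof}
If $n$ is odd, then $S^{n-1}$ is admissible, and this is the case $k=1$ of Lemma \ref{lem:handle}.

Let $n\ge10$ be even. Let $W=Y\times F$, with $Y$ from Lemma \ref{lem:three} and $F=\partial Z$ from $(*_{n-4})$. By Corollary \ref{cor:bubble}, we can choose $W$ with arbitrarily small error and an arbitrarily large hyperbolic ball. The proof of Lemma \ref{lem:handle} uses only one such metric. So we may attach $(W\setminus D^{n-1})\times D^1$ in place of the handle.

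The double of $Z$ is $S^{n-3}$, so $Y\times Z\subset Y\times D^{n-3}\subset S^n$. Since $H_1W=0$, both sides of $W$ in $S^n$ have perfect fundamental group. Surgeries on circles and $2$-spheres in their interiors make them simply connected without changing their homology \cite{Ke}. After a connected sum with a homotopy sphere, their union is again $S^n$.

Remove a small ball centred on $W$. We see that $D^{n-1}\times D^1$ is obtained from $(W\setminus D^{n-1})\times D^1$ by adding a simply connected cobordism on each side, ending in $D^{n-1}$. These cobordisms consist of handles of index at most $n-2$, to which Lemma \ref{lem:handle} applies.
\end{proof}

\begin{lem}\label{lem:thirteen}
Statement $(*_{13})$ holds.
\end{lem}

\begin{proof}
Let $G$ act on the first factor of $A=S^3\times T^7$. Start with the $G$-quotient of a tube on $U\times T^7$, cut off to a funnel at an arbitrarily large radius. By Lemmas \ref{lem:handle} and \ref{lem:top}, extend the metric over $A/G$ minus a ball in the regular part. Include a $0$-handle, so as to obtain a large hyperbolic ball, and end with a funnel over the round sphere. Close it up with the complement of a large hyperbolic ball in the admissible manifold $S^{10}$. Lifting gives a $G$-invariant metric with small error on $A$.

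By Proposition \ref{prop:embed}, $K(S^3,S^3)\times T^7\subset D^6\times T^7\subset S^{13}$. The complement $V_{13}$ is admissible by Lemma \ref{lem:top}. Apply Proposition \ref{prop:tubes} with $j=7$, and then choose $A$ and $Y$ with wide enough tubes. This gives a metric with small error on
\[
F=\big(K(S^3,Y)\times T^7\big)\cup V_{13}.
\]
As in dimension six, $F$ is a homology sphere. It contains one copy of $\Omega$, whose horocycle normally generates $\pi_1F$.

By \cite{Ke}, $F$ bounds a contractible manifold after a connected sum with a homotopy sphere. There are finitely many homotopy $13$-spheres \cite{KM}. So we can choose $A$ and $Y$ to work for the connected sums of $V_{13}$ with all of them, and then select the right one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} in the remaining cases]
By Lemma \ref{lem:thirteen} and Proposition \ref{prop:step}, $S^n$ is admissible for all odd $n\ge15$. We already know this for even $n\geq8$. Now let $n\geq14$ or $n\in\{10,12\}$, and let $M^n$ be any closed connected manifold. By Lemmas \ref{lem:top} and \ref{lem:funnel}, $M$ minus a ball has a metric with small error and a funnel over the round sphere. Glue it to the complement of a sufficiently large hyperbolic ball in $S^n$.
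\end{proof}

\begin{thebibliography}{Diam}

\bibitem[An]{An} M. T. Anderson, \emph{Dehn filling and Einstein metrics in higher dimensions}, J. Differential Geom. 73 (2006), 219--261.

\bibitem[Aub]{Aub} T. Aubin, \emph{M\'etriques riemanniennes et courbure}, J. Differential Geom. 4 (1970), 383--424.

\bibitem[Ba]{Ba} R. Bamler, \emph{Construction of Einstein metrics by generalized Dehn filling}, J. Eur. Math. Soc. 14 (2012), 887--909.

\bibitem[Bes]{Bes} A. L. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem[Bo]{Bo} C. B\"ohm, \emph{Non-compact cohomogeneity one Einstein manifolds}, Bull. Soc. Math. France 127 (1999), 135--177.

\bibitem[BBC]{BBC} C. B\"ohm, T. Buttsworth and B. Clarke, \emph{Scalar curvature along Ebin geodesics}, arXiv:2307.15788.

\bibitem[BD]{BD} J. Brock and N. Dunfield, \emph{Injectivity radii of hyperbolic integer homology 3-spheres}, Geom. Topol. 19 (2015), 497--523.

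\bibitem[Diam]{Diam} \emph{Diameter collapse of nearly Einstein 4-manifolds}, arXiv:2612.43262.

\bibitem[DG]{DG} A. Donos and J. P. Gauntlett, \emph{Holographic Q-lattices}, J. High Energy Phys. 04 (2014), 040.

\bibitem[EW]{EW} J.-H. Eschenburg and M. Y. Wang, \emph{The initial value problem for cohomogeneity one Einstein metrics}, J. Geom. Anal. 10 (2000), 109--137.

\bibitem[GL]{GL} M. Gromov and H. B. Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. 111 (1980), 423--434.

\bibitem[HJ]{HJ} U. Hamenst\"adt and F. J\"ackel, \emph{Stability of Einstein metrics and effective hyperbolization in large Hempel distance}, arXiv:2206.10438.

\bibitem[Heb]{Heb} J. Heber, \emph{Noncompact homogeneous Einstein spaces}, Invent. Math. 133 (1998), 279--352.

\bibitem[Hi]{Hi} M. W. Hirsch, \emph{Immersions of manifolds}, Trans. Amer. Math. Soc. 93 (1959), 242--276.

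\bibitem[IK]{IK} A. Ishibashi and H. Kodama, \emph{Stability of higher-dimensional Schwarzschild black holes}, Prog. Theor. Phys. 110 (2003), 901--919.

\bibitem[Kerr]{Kerr} \emph{Einstein metrics on the four-sphere from Kerr}, arXiv:2612.45232.

\bibitem[Ke]{Ke} M. Kervaire, \emph{Smooth homology spheres and their fundamental groups}, Trans. Amer. Math. Soc. 144 (1969), 67--72.

\bibitem[KM]{KM} M. Kervaire and J. Milnor, \emph{Groups of homotopy spheres I}, Ann. of Math. 77 (1963), 504--537.

\bibitem[KN]{KN} D. Korotkin and H. Nicolai, \emph{A periodic analog of the Schwarzschild solution}, arXiv:gr-qc/9403029.

\bibitem[Lo]{Lo} J. Lohkamp, \emph{Metrics of negative Ricci curvature}, Ann. of Math. 140 (1994), 655--683.

\bibitem[Msr]{Msr} J. Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. 120 (1965), 286--294.

\bibitem[My1]{My1} R. C. Myers, \emph{Higher-dimensional black holes in compactified space-times}, Phys. Rev. D 35 (1987), 455--466.

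\bibitem[My2]{My2} R. Myers, \emph{Excellent 1-manifolds in compact 3-manifolds}, Topology Appl. 49 (1993), 115--127.

\bibitem[Oz]{Oz} T. Ozuch, \emph{Positive Einstein metrics on infinitely many four-manifolds}, arXiv:2610.08052.

\bibitem[Wa1]{Wa1} C. T. C. Wall, \emph{Geometrical connectivity I}, J. London Math. Soc. (2) 3 (1971), 597--604.

\bibitem[Wa2]{Wa2} C. T. C. Wall, \emph{Surgery on compact manifolds}, 2nd ed., Amer. Math. Soc., 1999.

\end{thebibliography}

\end{document}
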